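\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}\newcommand{\R}{\mathbb R}
\newcommand{\dG}{\mathrm d\Gamma}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Exact large deviations for the dynamics of Bose gases,\\
from the mean-field to the Gross--Pitaevskii regime}
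\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the moment generating function of a one-particle observable in a time-evolved gas of $N$ bosons, up to a bounded factor, on a complex disc independent of $N$. This gives, at every time, a large deviation principle near the mean with an exact analytic rate function, and an exponential moment bound for the number of excitations. The result covers mean-field dynamics of product states, including Coulomb forces, and the Gross--Pitaevskii gas driven out of its ground state by a time-analytic potential of any strength. It also covers all scalings $0<\beta\le1$ for product states cooled for a short imaginary time.
\end{abstract}

\section{Introduction}

This paper concerns $N$ bosons described on $L^2_s(\R^{3N})$ by
\begin{equation}
H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+V_{\rm ext}(x_j)\big)+\mathcal V_N,\qquad
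\mathcal V_N=\frac1N\sum_{i<j}V_N(x_i-x_j),
\end{equation}
where $V_N(x)=N^{3\beta}V(N^\beta x)$ and $0\le\beta\le1$. In the mean-field regime $\beta=0$ we take $V$ real and even with $V^2\le C(1-\Delta)$, and we put $w=V$. For $\beta>0$ we take $V\ge0$ bounded, radial and compactly supported. We then set $w_N=V_Nf_N$, where
\[
\Big(-\Delta+\frac1{2N}V_N\Big)f_N=0,\qquad f_N(x)\to1\quad(|x|\to\infty).
\]
The limit $w$ of $w_N$ is $g$ times the Dirac mass. Here $g=\int V$ for $\beta<1$, while in the Gross--Pitaevskii regime $\beta=1$ the number $g/8\pi$ is the scattering length of $V$.

In an additional potential $W(t)$, a condensate follows the equation
\begin{equation}\label{eq:eff}
i\partial_t\varphi_t=\big(-\Delta+V_{\rm ext}+W(t)+w*|\varphi_t|^2\big)\varphi_t ;
\end{equation}
see \cite{ESY,BS} for its derivation when $\beta=1$. Let $O$ be a bounded self-adjoint operator on $L^2(\R^3)$ and $\cO_N=\sum_jO^{(j)}$. Condensation means that $\cO_N/N$ obeys a law of large numbers with limit $\la\varphi_t,O\varphi_t\ra$. The central limit theorem was proved in \cite{BKS,BSS} for $\beta=0$, by Rademacher \cite{R} for $0<\beta<1$, and by Caraci, Oldenburg and Schlein \cite{COS} for $\beta=1$.

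Much less is known about deviations of $\cO_N/N$ of order one. For $\beta=0$, Kirkpatrick, Rademacher and Schlein \cite{KRS} proved an exponential upper bound. Rademacher and Seiringer \cite{RS} added a lower bound and allowed Coulomb forces. These bounds agree to second order in the size of the deviation, but they do not show that a rate function exists. Exponential concentration of the number of excitations for $\beta=0$ is proved in \cite{GRD}. For $\beta=1$, exponential bounds are known for equilibrium and low-energy states \cite{NR,BBR}. Around a moving condensate, the strongest estimate we know of controls the third moment of the number of excitations, for suitably prepared data \cite{CZW}.

We prove that the rate function exists near the mean, and we identify it.

\subsection{The many-body states}

We treat three situations. In each of them $\varphi$ is normalized.

\medskip
\textit{(I) Mean-field dynamics.} Here $\beta=0$, $V_{\rm ext}=W=0$, $\varphi\in H^2$ and $\psi_{N,t}=e^{-itH_N}\varphi^{\otimes N}$.

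\medskip
\textit{(II) The driven Gross--Pitaevskii gas.} Here $\beta=1$ and $V_{\rm ext}=|x|^2$. Let $\psi_N^{\rm gs}$ be the normalized ground state of $H_N$, with energy $E_N$. Then $\psi_{N,t}$ is defined by
\begin{equation}\label{eq:driven}
i\partial_t\psi_{N,t}=\Big(H_N-E_N+\sum_jW(t,x_j)\Big)\psi_{N,t},\qquad \lim_{t\to-\infty}\psi_{N,t}=\psi_N^{\rm gs}.
\end{equation}
The real potential $W$ is analytic in time in the following sense. There are $R,\gamma_0>0$ such that, for every $k$, it extends to a holomorphic map from $\{\Re z<-R\}\cup\{|\Im z|<1/R\}$ to $C_b^k(\R^3)$ with $\|W(z)\|_{C^k_b}\le C_ke^{\gamma_0\Re z}$. An example is the ramp $Y(x)/(1+e^{-\gamma_0t})$, for any real $Y\in C_b^\infty$ and any speed $\gamma_0$. We let $\varphi>0$ be the minimizer of $\int(|\nabla\varphi|^2+|x\varphi|^2+\frac g2|\varphi|^4)$, with energy $e_{\rm GP}$ and chemical potential $\mu$.

\medskip
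\textit{(III) Cooled product states.} Here $0<\beta\le1$, $V_{\rm ext}=W=0$, $\varphi\in H^6$ and
\[
\psi_{N,t}=e^{-itH_N}\psi_{N,0},\qquad \psi_{N,0}=e^{-\tau H_N}\varphi^{\otimes N}/\|e^{-\tau H_N}\varphi^{\otimes N}\| .
\]
The cooling time $\tau\in(0,\tau_0]$ is fixed, and $\tau_0>0$ depends only on $V$, $\beta$ and $\varphi$.

\medskip
In case (II) we write $h=-\Delta+|x|^2-\mu$, $\nu_0=g\|\varphi\|_4^4$ and $X^k=D((-\Delta+|x|^2)^{k/2})$. In the other cases $h=-\Delta$, $\nu_0=0$ and $X^k=H^k$. An \emph{observable} is a bounded self-adjoint operator on $L^2$ which is also bounded on $X^2$.

\subsection{The limiting boundary value problem}

Fix $t\in\R$. Put $t_0=0$ in cases (I) and (III), and let $t_0<t$ be sufficiently negative in case (II). We define a path in complex time by $z(-s)=\overline{z(s)}$ and
\[
z(s)=\begin{cases}
t+s(t-t_0),&-1\le s\le0,\\
t_0+(1-i)(s+1),&s<-1,\text{ in case (II)},\\
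-i\tau(s+1),&-2\le s<-1,\text{ in case (III)}.
\end{cases}
\]
The parameter interval is $[-1,1]$, $\R$ and $[-2,2]$ in the three cases. A dot denotes $\partial_s$, and $\zeta=i\dot z$. Note that $\Re\zeta\ge0$.

\begin{definition}
For an observable $O$ and $\lambda\in\mathbb C$, we look for $X^2$-valued functions $u(s),v(s)$ such that, for $s\ne0$,
\begin{equation}\label{eq:bvp}
\dot u=-\zeta Ku,\qquad \dot v=\bar\zeta K^*v,\qquad K=h+W(z)+w*\varrho,\qquad \varrho=\frac{\bar vu}{\la v,u\ra},
\end{equation}
and such that
\begin{equation}\label{eq:jump}
u(0+)=e^{\lambda O}u(0-),\qquad v(0-)=e^{\bar\lambda O}v(0+).
\end{equation}
We require $u=\varphi$ at the left end of the interval and $v=\varphi$ at the right end. In case (II), both functions must converge to multiples of $\varphi$ at both ends. The number $m=\la v,u\ra$ does not depend on $s$, and the \emph{action} is
\[
S(\lambda)=\log m+\frac12\int\zeta\,(\nu-\nu_0)\,ds,\qquad \nu=\int\varrho\,(w*\varrho)\,dx .
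\]
\end{definition}

Problems with a forward and a backward unknown appear formally in the variational approach of Balian and V\'en\'eroni \cite{BV}. The next proposition is proved in Section~\ref{sec:prop}.

\begin{proposition}\label{prop:bvp}
For small $|\lambda|$, the problem has a locally unique solution, with $(u,\bar v)$ holomorphic in $\lambda$. For $\lambda=0$ and $|s|\le1$, $u(s)=v(s)$ is a multiple of $\varphi_{z(s)}$, where $\varphi_t$ is a normalized solution of \eqref{eq:eff}. Its datum $\varphi_{t_0}$ equals $\varphi$ in case (I), tends to $\varphi$ as $t_0\to-\infty$ in case (II), and is $\varphi+O(\tau)$ in $H^2$ in case (III). The function $\Lambda(\lambda)=S(\lambda)-S(0)$ is holomorphic, real for real $\lambda$, and
\begin{equation}\label{eq:HJ}
\Lambda'(\lambda)=\la v(0\pm),Ou(0\pm)\ra/m .
\end{equation}
If $0<\beta<1$ and $N$ is large, the same holds with $w_N$ in place of $w$. Denote the resulting objects by $\varphi_{N,t}$, $S_N$ and $\Lambda_N$. Then $|\Lambda_N-\Lambda|\le C(N^{\beta-1}+N^{-2\beta})$ on a disc independent of $N$.
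\end{proposition}

For $\beta\in\{0,1\}$ we set $\varphi_{N,t}=\varphi_t$, $S_N=S$ and $\Lambda_N=\Lambda$.

\subsection{Large deviation principle}

\begin{theorem}\label{thm:main}
Consider any of the cases (I), (II), (III). For every $t\in\R$ and every observable $O$ there are $\lambda_0,C>0$ such that, for all large $N$ and all complex $|\lambda|\le\lambda_0$,
\[
\la\psi_{N,t},e^{\lambda\cO_N}\psi_{N,t}\ra=\exp\big(N\Lambda_N(\lambda)+R_N(\lambda)\big),\qquad |R_N(\lambda)|\le C|\lambda| ,
\]
with $R_N$ holomorphic. The constants depend on $O$ only through its norms on $L^2$ and $X^2$.
\end{theorem}

In particular $\Lambda$ does not depend on the auxiliary time $t_0$. Let
\[
I(x)=\sup_{-\lambda_0\le\lambda\le\lambda_0}\big\{\lambda x+\lambda\Lambda'(0)-\Lambda(\lambda)\big\},
\]
and define $I_N$ in the same way from $\Lambda_N$. Put $\mathsf M(y)=(2\pi)^{-1/2}\int_0^\infty e^{-yr-r^2/2}dr$.

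\begin{corollary}\label{cor:ldp}
(a) For every $t$ there are $c,C>0$ such that the number of excitations $\cN_t=\sum_j(1-|\varphi_{N,t}\ra\la\varphi_{N,t}|)^{(j)}$ satisfies $\la\psi_{N,t},e^{c\cN_t}\psi_{N,t}\ra\le C$ for all large $N$.

(b) Suppose that $\varphi_t$ is not an eigenvector of $O$. Then $\Lambda''(0)>0$, and there is $x_0>0$ such that $I$ is analytic on $[-x_0,x_0]$ and
\begin{equation}\label{eq:ldp}
\lim_{N\to\infty}\frac1N\log\mathbb P_{\psi_{N,t}}\big(\cO_N/N-\la\varphi_t,O\varphi_t\ra\ge x\big)=-I(x),\qquad 0<x<x_0 .
\end{equation}
More precisely, with $\sigma_N^2=\Lambda_N''(0)$ and uniformly for $0\le x\le x_0$,
\begin{equation}\label{eq:cramer}
\mathbb P_{\psi_{N,t}}\big(\cO_N/N-\Lambda_N'(0)\ge x\big)=e^{-NI_N(x)}\,\mathsf M\big(\sqrt Nx/\sigma_N\big)\big(1+O(x+N^{-1/2})\big).
\end{equation}
\end{corollary}

Lower tails follow on replacing $O$ by $-O$. Formula \eqref{eq:cramer} covers every scale from the central limit theorem to deviations of order $N$. In case (I), \eqref{eq:ldp} closes the gap between the bounds of \cite{KRS,RS}. For $\beta=1$, the rate function depends on $V$ only through the scattering length.

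The result has two limitations. It is local in $x$, with $x_0$ depending on $t$. Moreover, for $\beta>0$ the proof uses that $\psi_{N,t}$ continues to complex times. We therefore do not treat a sudden release of the trap, the value $\tau=0$, or the initial data of \cite{R}.

The proof rests on a sharp upper bound for complex $\lambda$. Once the generating function divided by $e^{N\Lambda_N}$ is bounded on a disc, the Schwarz lemma gives the lower bound. To get the upper bound we conjugate the dynamics by a non-unitary map built from $(u,v)$, which removes the terms of order $N$ and $\sqrt N$. For $\beta>0$ this map damages the short-range correlations, and we restore them by a second conjugation. The remaining error is controlled by the energy of the excitations. It is absorbed by giving the time path a small slope.

Complex time paths are familiar from adiabatic theory \cite{JKP}. Weights exponential in the number of excitations were used in \cite{KRS,RS}. Our sum of squares follows ideas of \cite{BFS,Br,BK}.

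\section{Proof of Results}

\subsection{Preliminaries}

Constants never depend on $N$, which is taken large. We use the standard fact that \eqref{eq:eff} is globally well posed and preserves $X^2$ in case (I) and $X^6$ in the other cases; see \cite{Ca,Cz}.

The map $(f_1,f_2,f_3)\mapsto(w*(f_1f_2))f_3$ is bounded on $X^2$, and for $\beta>0$ also on $X^4$ and $X^6$. It is bounded into $L^2$ when one argument is in $L^2$ and the others are in $X^2$. For $\beta=0$ this follows from
\begin{equation}\label{eq:hardy}
\sup_x\|V(x-\cdot)f\|_2\le C\|f\|_{H^1}.\end{equation}
For $\beta>0$ it follows from Sobolev's inequality, and it holds uniformly for $w_N$. Furthermore,
\begin{equation}\label{eq:wN}
\|(w_N-w)*f\|_{H^k}\le C\eps_N\|f\|_{H^{k+2}},
\end{equation}
with $\eps_N=N^{\beta-1}+N^{-2\beta}$ for $\beta<1$ and $\eps_N=N^{-2}$ for $\beta=1$. Indeed $w_N$ is even, has range $CN^{-\beta}$, and has integral $g+O(N^{\beta-1})$, exactly $g$ if $\beta=1$.

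\medskip
\textit{Correlations.} Let $\beta>0$. Take a smooth radial $0\le\Xi\le1$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. For a small $\ell>0$, to be fixed independently of $N$, put $\omega=(1-f_N)\Xi(\cdot/\ell)$. Newton's theorem gives
\begin{equation}\label{eq:omega}
-2\Delta\omega=\frac{w_N-U}N,\qquad 0\le\omega\le\min\Big(1,\frac C{N|x|}\Big),\qquad|\nabla\omega|\le\frac C{N|x|^2},
\end{equation}
where $U$ is bounded uniformly in $N$ and supported in $|x|\le\ell$. Hence $N\|\omega\|_2\le C\ell^{1/2}$ with $C$ independent of $\ell$. Also $\|\nabla\omega\|_1+\|\nabla\omega\|_2^2\le C/N$; for the second term, test the equation against $\omega$. For $\xi$ bounded in $X^2$ we define
\[
k^\xi(x,y)=\omega(x-y)\xi(x)\xi(y),\qquad j^\xi_x(y)=\nabla\omega(x-y)\xi(x)\xi(y).
\]
The kernel $j^\xi$ has operator norm $O(N^{-1})$ and Hilbert--Schmidt norm $O(N^{-1/2})$.

\medskip
\textit{Polynomials in the fields.} Let $\phi\in X^2$ be normalized and $q=1-|\phi\ra\la\phi|$. With the usual annihilation operators, set
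\[
a_0=a(\phi),\qquad c_x=a_x-\phi(x)a_0,\qquad \cN=\dG(q),\qquad\cM=\cN+1 .
\]
Write $c(f)=\int\bar fc_x$ for $f\in L^2(\R^3)$ and $c(F)=\int\bar Fc_xc_y$ for $F\in L^2(\R^6)$. The symbol $\sharp$ stands for an optional adjoint. We work on sectors with $N+O(1)$ particles, and $\Gamma(G)$ denotes the tensor power of $G$.

A \emph{monomial} is a product of factors
\[
a_0^\sharp/\sqrt N,\qquad c^\sharp(f),\qquad c^\sharp(F),\qquad \dG(qYq),
\]
with $\|f\|_2,\|F\|_2,\|Y\|\le C$. These factors have degrees $0,1,2,2$. A \emph{polynomial of order $p$} is a sum of monomials in which a monomial of degree $d$ has a coefficient $O(N^{-(d-p)_+/2})$. The number of terms and of factors is always bounded. We write $P_p$ for any such polynomial.

Orders add under multiplication, and $N^{-1/2}P_{p+1}$ has order $p$. Since $\cM\le CN$, we have $\|P_p\eta\|\le C\|\cM^{p/2}\eta\|$. Since a monomial shifts $\cN$ by a fixed amount, we also have
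\[
|\la\eta',P_2\eta\ra|\le C\|\eta'\|_\cM\|\eta\|_\cM,\qquad \|\eta\|_\cM=\|\cM^{1/2}\eta\| .
\]

\begin{lemma}\label{lem:C}
Let $k\in L^2(\R^6)$ be symmetric, $\varkappa=N\|k\|_2\le C$ and $\cC=\frac12c^*(k)a_0^2$.

(a) Conjugation by $e^{\cC^\sharp}$ changes a polynomial of order $p$ by $\varkappa P_p$, and changes $a_0^\sharp$ by $\varkappa P_1$.

(b) If $|\theta'|\le1$, $0<\theta\le1$ and $2e^4\varkappa\le\theta$, then
$\|e^{\theta'\cN}(e^{\cC^\sharp}-1)e^{-(\theta'+\theta)\cN}\|\le2e^4\varkappa/\theta$.
\end{lemma}

\begin{proof}
Put $\tilde k=(q\otimes q)k$ and $b_x=c^*(\tilde k(x,\cdot))a_0^2$. The operator $\cC$ commutes with $a_0$ and $c_x^*$, and
\begin{equation}\label{eq:conj}
\begin{aligned}
e^\cC a_0^*e^{-\cC}&=a_0^*+c^*(k)a_0,\qquad\quad e^\cC c_xe^{-\cC}=c_x-b_x,\\
e^\cC c_xc_ye^{-\cC}&=c_xc_y-\tilde k(x,y)a_0^2-b_xc_y-b_yc_x+b_xb_y .
\end{aligned}
\end{equation}
Integrating these formulas against $f$, $F$ or $Y$ proves (a) for each factor, hence for products. Taking adjoints gives the statement for $\cC^*$.

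On the subspace $\cN=n$ we have $\|\cC^\sharp\|\le\varkappa(n+2)$. So the $j$-th term of the series in (b) has norm at most
\[
\frac{(e^2\varkappa)^j}{j!}\sup_n e^{-\theta n}(n+2j)^j\le(e^4\varkappa/\theta)^j .\qedhere
\]
\end{proof}

Finally, in case (II) we use the following result of Brennecke, Schlein and Schraven \cite[Theorem 1.1]{BrSS}. There are $c,C>0$ such that
\begin{equation}\label{eq:BSS}
H_N\ge Ne_{\rm GP}+c\,\dG(1-|\varphi\ra\la\varphi|)-C .
\end{equation}

\subsection{Proof of Proposition \ref{prop:bvp}}\label{sec:prop}

The reflection $(u,v)(s)\mapsto(v,u)(-s)$ maps solutions to solutions and conjugates $\lambda$ and $S$. Given local uniqueness, $S$ is therefore real for real $\lambda$, and $u(0)=v(0)$ when $\lambda=0$.

\medskip
\textit{Existence in case (I).} Since $\zeta$ is imaginary, \eqref{eq:bvp} defines a holomorphic flow for $(u,\bar v)\in H^2\times H^2$ near the Hartree solution. Put $u(-1)=\varphi$, evolve to $s=0$, apply \eqref{eq:jump}, and evolve to $s=1$. For $\lambda=0$ the resulting map $\bar v(-1)\mapsto\bar v(1)$ is the identity. The implicit function theorem solves $v(1)=\varphi$ for small $\lambda$.

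\medskip
\textit{A deformed path.} In cases (II) and (III) we also need a path of positive slope. For $L\ge1$ and $\eps\ge0$, add $i\eps(e^{L|s|}-1)/L$ to $z(s)$ on $[-1,0]$. For $s<-1$, extend this shift as a constant in case (II), and linearly to the value $0$ at $s=-2$ in case (III). Keep $z(-s)=\overline{z(s)}$. Then
\begin{equation}\label{eq:slope}
r(s):=\Re\zeta(s)=\eps e^{L|s|},\qquad|\Im z(s)|\le r(s)/L\qquad(|s|<1).
\end{equation}
We assume that $\hat\eps=\eps e^L$ is small. A superscript $\circ$ refers to the undeformed path.

Fix $0<\gamma<\gamma_0$ small in case (II), and $\gamma=0$ in case (III). Put $\varpi(s)=e^{\gamma(|s|-1)_+}$. Let $\|a\|_{(k)}$ be the norm of $\varpi a$ in $L^2_sX^k\cap L^\infty_sX^k$.

A \emph{reference pair} is a solution $(u^\circ,v^\circ)$ of \eqref{eq:bvp} on the undeformed path, bounded in $X^6$, with $\la v^\circ,u^\circ\ra=1$ and with $u^\circ=v^\circ$ continuous on $[-1,1]$. For $|s|>1$ we require that $u^\circ-\varphi$, $v^\circ-\varphi$ in $X^2$ and $W$ in $L^\infty$ are $O(\delta_0)$. Here $\delta_0$ is a small number whose choice does not involve the part $|s|<1$.

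With $\Pi=|u^\circ\ra\la v^\circ|$, $a_\perp=(1-\Pi)a$ and $b_\perp=(1-\Pi^*)b$, the variation of $\varrho$ in the direction $(a,b)$ is $D=\overline{v^\circ}a_\perp+\overline{b_\perp}u^\circ$.

\begin{lemma}[The linearized problem]\label{lem:lin}
For small $\hat\eps$ and $0\le\theta\le1$, consider
\begin{align*}
\dot a&=-\zeta ha-\zeta^\circ(K^\circ-h)a-\Pi a-\theta\zeta^\circ(w*D)u^\circ+f_1,\\
\dot b&=\bar\zeta hb+\overline{\zeta^\circ}(K^\circ-h)^*b+\Pi^*b+\theta\overline{\zeta^\circ}(w*\bar D)v^\circ+f_2 .
\end{align*}
Require that $a$ vanishes at the left end, that $b$ vanishes at the right end, and that both have prescribed jumps at $s=0$. For $k\in\{0,2,4,6\}$ there is a unique solution with $\|(a,b)\|_{(k)}\le C\mathsf d_k$. Here $\mathsf d_k$ is $\|(f_1,f_2)\|_{(k)}$ plus the $X^k$-norms of the jumps, and $C$ does not depend on $\eps,L,\theta$.
\end{lemma}

\begin{proof}
We first prove the bound for $k=0$. Consider
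\[
\mathfrak q=\varpi^2\big(e^\kappa\|a_\perp\|_2^2-e^{-\kappa}\|b_\perp\|_2^2\big)
\]
with a continuous real function $\kappa(s)$. The projection $\Pi$ commutes with $\partial_s+\zeta^\circ K^\circ$, and $[h,\Pi]$ is bounded. So $a_\perp,b_\perp$ solve the projected equations up to errors $O(\hat\eps\|(a,b)\|_2)$. If $u^\circ=v^\circ$ and $\kappa=0$, the terms containing $\zeta^\circ$ contribute to $\varpi^{-2}\dot{\mathfrak q}$ the amount
\begin{equation}\label{eq:cone}
-2\Re\Big\{\zeta^\circ\Big(\la a_\perp,K^\circ a_\perp\ra+\la b_\perp,K^\circ b_\perp\ra+\theta g\|D\|_2^2\Big)\Big\}.
\end{equation}
For $|s|<1$ this vanishes. There the additional term $(\zeta-\zeta^\circ)h=rh$ has a favourable sign up to $O(\hat\eps)$, and a nonzero $\kappa$ costs $C|\kappa|\|(a_\perp,b_\perp)\|_2^2$. We absorb this cost by taking $\kappa(0)=0$ and $\dot\kappa=-M(|\kappa|+\kappa_0)$, with $M$ large and then $\kappa_0>0$ so small that $|\kappa(\pm1)|\le\delta_0$.

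For $|s|>1$ in case (III), the Laplacian has a favourable sign and the other coefficients are $O(\tau)$. We take $\dot\kappa=-1/2$. In case (II) we keep $\kappa$ constant. There $\Re\zeta^\circ=1$, and $h+g\varphi^2$ is strictly positive on the complement of its ground state $\varphi$. Thus \eqref{eq:cone} dominates the errors, whose relative size is $O(\delta_0+\gamma)$.

Integrating $\dot{\mathfrak q}$ and using the boundary conditions, we obtain
\[
\int\varpi^2\|(a_\perp,b_\perp)\|_2^2\,ds\le C\big(\mathsf d_0+\hat\eps\|(a,b)\|_{(0)}\big)\|(a,b)\|_{(0)} .
\]
The remaining component $\alpha=\la v^\circ,a\ra$ satisfies
\[
|\dot\alpha+\alpha|\le C\big(\|(a_\perp,b_\perp)\|_2+\hat\eps\|a\|_2+\|f_1\|_2\big),
\]
and $\la u^\circ,b\ra$ satisfies the same inequality backwards in $s$. This controls their weighted $L^2_s$-norms. Duhamel's formula on unit intervals controls the $L^\infty_s$-norm. Hence $\|(a,b)\|_{(0)}\le C\mathsf d_0$.

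For $k>0$, apply this bound to $h^{k/2}(a,b)$. The commutator terms are at most $C\|(a,b)\|_{(k-1)}$, and they are absorbed by interpolation.

For $\theta=0$ the system decouples into a forward and a backward Cauchy problem, both exponentially stable for $|s|>1$ in case (II). The method of continuity gives existence for all $\theta$.
\end{proof}

\textit{Existence in cases (II) and (III).} Given a reference pair, add $-(\la v^\circ,u\ra-1)u$ to the right side of the first equation in \eqref{eq:bvp}, and $(\la u^\circ,v\ra-1)v$ to the second. Since $\varrho$ is invariant under rescaling of $u$ and $v$, solutions of the modified system give solutions of \eqref{eq:bvp} after multiplication by scalar functions of $s$. These scalars converge at infinity because of the weight $\varpi$. The linear part of the modified system is the one in Lemma~\ref{lem:lin} with $\theta=1$. Small residuals can therefore be removed by the contraction principle.

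First take $t=t_0$ and $\lambda=\eps=0$, so that $\zeta=0$ on $[-1,1]$. In case (II) use the constant pair $(\varphi,\varphi)$, which is a reference pair for $W=0$, and treat $W$ as a perturbation in the norm $\|\cdot\|_{(6)}$. This works for sufficiently negative $t_0$. In case (III), Duhamel's formula is directly a contraction in $H^6$ for small $\tau$, and $u-\varphi$, $v-\varphi$ are $O(\tau)$ in $H^2$. In both cases $u(0)=v(0)$, and we let $\varphi_{t_0}$ be its normalization.

For general $t$, insert on $[-1,1]$ the real-time evolution from $t_0$ to $t$ and back. After normalization this gives a reference pair. The inserted part does not contribute to $S(0)$.

Now switch on $\eps$ and $\lambda$, and replace $w$ by $w_N$ if $0<\beta<1$. The residual in the norm $\|\cdot\|_{(2)}$ is $O(\hat\eps+|\lambda|+\eps_N)$, by \eqref{eq:wN}. We get a locally unique solution at that distance from the reference pair, holomorphic in $\lambda$ on a disc independent of $\eps,L,N$. For $\lambda=0$ the same argument works in $\|\cdot\|_{(4)}$. Lemma~\ref{lem:lin} with $k=0$, applied to differences, shows that the solution is Lipschitz in $\eps$ in the norm $\|\cdot\|_{(0)}$. It also shows that replacing $w$ by $w_N$ changes the solution, and hence $S$, by $O(\eps_N)$.

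\medskip
\textit{Variation of the action.} Let primes mark the solution for a neighbouring path and a neighbouring $\lambda$. Differentiating $\la v,u'\ra$ in $s$ gives
\[
m'-m=\la v(0+),(e^{\lambda'O}-e^{\lambda O})u'(0-)\ra-\int\la v,(\zeta'K'-\zeta K)u'\ra\,ds .
\]
In $S'-S$ the variation of $\varrho$ cancels to first order. Put $E=\la v,Ku\ra/m-(\nu-\nu_0)/2$. By \eqref{eq:bvp}, $\dot E=\dot z\int\varrho\,\partial_zW$ for $s\ne0$. Up to an error quadratic in the change of the parameters, we find
\begin{equation}\label{eq:var}
S'-S=(\lambda'-\lambda)\frac{\la v(0\pm),Ou(0\pm)\ra}m-i\int_{s\ne0}\partial_s\big((z'-z)E\big)ds .
\end{equation}
This proves \eqref{eq:HJ} and completes the proof of Proposition~\ref{prop:bvp}.\qed

\begin{lemma}[Properties of the deformed solution]\label{lem:def}
In cases (II) and (III), $S_N(\lambda)$ does not depend on $\eps$. In cases (I) and (II), $S(0)=0$. For $|s|<1$ put $\phi=v/\|v\|_2$ and $\hat u=u/\la\phi,u\ra$. Then, in cases (II) and (III),
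\begin{equation}\label{eq:y}
\|\hat u-\phi\|_{X^2}\le C\big(r/L+|\lambda|\big),\qquad\|\partial_s(\hat u-\phi)\|_2\le C(r+|\lambda|),
\end{equation}
with $C$ independent of $\eps$ and $L$.
\end{lemma}

\begin{proof}
When $\eps$ varies, $z'-z$ vanishes at $s=0$. At the ends, either $z'-z$ or $E$ vanishes. So \eqref{eq:var} gives $\partial_\eps S_N=0$.

In case (I), $S(0)=0$ is immediate. In case (II) it suffices to consider $t=t_0$. The solution is Lipschitz in $t_0$, and $E$ is continuous at $s=0$ because $\lambda=0$. By \eqref{eq:var}, $S(0)$ is independent of $t_0$. It tends to zero as $t_0\to-\infty$.

From \eqref{eq:bvp}, the difference $d=\hat u-\phi$ satisfies
\[
\dot d=-i\Im\zeta\,\big(Kd+(K-K^*)\phi\big)-r(K\hat u+K^*\phi)+\Re\la\phi,\zeta K\phi\ra(\hat u+\phi).
\]
Since $\varrho=|\phi|^2+\bar\phi d$, the operator $K-K^*$ is $O(\|d\|_{X^2}+r)$ on $X^2$. For $\lambda=0$ the solution is bounded in $X^4$. Hence $\dot d=-i\Im\zeta\,hd+O(\|d\|_{X^2}+r)$ in $X^2$, with $d(0)=0$. Gronwall's lemma gives $\|d(s)\|_{X^2}\le C|\int_0^sr|\le Cr(s)/L$. Switching on $\lambda$ changes $d$ by $O(|\lambda|)$ in $X^2$. The second bound in \eqref{eq:y} now follows from the equation.
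\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

From now on $w$ stands for $w_N$ if $0<\beta<1$. In cases (II) and (III) we use the deformed path.

Let $H(z)=H_N$ in cases (I) and (III), and $H(z)=H_N-E_N+\dG(W(z))$ in case (II). Let $\Psi_s$ solve
\[
\dot\Psi=-\zeta H(z)\Psi,\qquad\Psi_{0+}=e^{\lambda\cO_N}\Psi_{0-},
\]
and put $Z_N(\lambda)=\la\Psi_{0-},\Psi_{0+}\ra$. In cases (I) and (III) we start from $\varphi^{\otimes N}$. Then $Z_N(\lambda)$ is the overlap of the final vector with $\varphi^{\otimes N}$.

In case (II), iteration of
\[
\psi_{N,z}=\psi_N^{\rm gs}-i\int_0^\infty e^{-i\sigma(H_N-E_N)}\dG(W(z-\sigma))\,\psi_{N,z-\sigma}\,d\sigma
\]
extends the solution of \eqref{eq:driven} holomorphically to the domain of $W$. The extension tends to $\psi_N^{\rm gs}$ as $\Re z\to-\infty$. We take $\Psi_s=\psi_{N,z(s)}$ for $s<0$. Since $\la\Psi_{-s},\Psi_s\ra$ is constant for $s>0$,
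\begin{equation}\label{eq:Zinf}
|Z_N(\lambda)|\le\liminf_{s\to\infty}\|\Psi_s\| .
\end{equation}
In all cases the generating function of the theorem equals $Z_N(\lambda)/Z_N(0)$. The vectors $\Psi_s$ lie in $D(H_N)$, and all conjugations below preserve this domain.

\medskip
\textit{The moving frame.} Choose a unit vector $\phi(s)\in X^2$ and a real number $\kappa(s)$, both piecewise $C^1$ (the former in $L^2$). Set
\[
\hat u=\frac u{\la\phi,u\ra},\qquad\hat v=\frac v{\la\hat u,v\ra},\qquad\xi=e^\kappa\hat u,\qquad\chi=e^{-\kappa}\hat v,\qquad\vartheta=\frac{e^\kappa}{\la\phi,u\ra}.
\]
Then $\la\chi,\xi\ra=1$ and $\varrho=\bar\chi\xi$. The number
\[
\delta=\|\xi-\phi\|_{X^2}+\|\chi-\phi\|_{X^2}
\]
will always be small. Note that $|\kappa|\le C\delta$. Define the invertible operator
\[
Gf=\vartheta\big(f-\la\phi,f\ra\hat u+\la\chi,f\ra\phi\big).
\]
It satisfies $Gu=\phi$ and $G^*\phi=v/\bar m$. For $f\perp\phi$ we have $G^{-1}f=\vartheta^{-1}(f-\la\chi,f\ra\xi)$.

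With $K_\phi=h+w*|\phi|^2$, let
\[
\cL=\dG\big(q(K_\phi-\la\phi,K_\phi\phi\ra)q\big)+\Gamma(G)\Big(\mathcal V_N-\dG(w*\varrho)+\frac{N\nu}2\Big)\Gamma(G)^{-1}.
\]
We denote by $\cH_\phi$ the symmetric operator obtained for $\xi=\chi=\phi$. In case (II), $\cH_\varphi=H_N-Ne_{\rm GP}$, and we put $e_N=E_N-Ne_{\rm GP}$. In the other cases $e_N=0$. Finally let $\mathcal W=\dG(q(W-\la\phi,W\phi\ra)q)$.

\begin{lemma}[Action of the frame]\label{lem:frame}
The vector $\tilde\eta=\exp\big(-\frac N2\int^s\zeta(\nu-\nu_0)\big)\Gamma(G)\Psi$, with the integral starting at the left end, solves
\[
\partial_s\tilde\eta=-\big[\dG(J)-\dot\kappa\cN+\zeta(\cL-e_N+\mathcal W)+\dG(qYq)\big]\tilde\eta .
\]
Here $J^*=-J$, $J\phi=-\dot\phi$, $\|J\|\le C\|\dot\phi\|_2$ and $\|Y\|\le C\delta(|\zeta|+\|\dot\phi\|_2)$.
\end{lemma}

\begin{proof}
We have
\[
H(z)=\dG(K)+\big(\mathcal V_N-\dG(w*\varrho)+N\nu/2\big)-N(\nu-\nu_0)/2-e_N .
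\]
It remains to compute $\partial_s+\mathsf D=G(\partial_s+\zeta K)G^{-1}$. From $G^{-1}\phi=u$ we get $\mathsf D\phi=-\dot\phi$. The projection $|\xi\ra\la\chi|=|u\ra\la v|/m$ commutes with $\partial_s+\zeta K$. So for $f(s)\perp\phi(s)$,
\[
(\partial_s+\mathsf D)f=(1-|\hat u\ra\la\phi|)(\dot f+\zeta Kf)-(\dot\vartheta/\vartheta)f .
\]
Using $\la\phi,\dot f\ra=-\la\dot\phi,f\ra$, this becomes
\[
\mathsf Df=\la\dot\phi,f\ra\phi+\zeta qKf+\la\dot\phi-\bar\zeta K^*\phi,f\ra(\hat u-\phi)-\big(\dot\kappa+\zeta\la\phi,K\hat u\ra-\la\dot\phi,\hat u\ra\big)f .
\]
Take $J=-|\dot\phi\ra\la\phi|+|\phi\ra\la q\dot\phi|+\la\dot\phi,\phi\ra q$. The claim follows because $\hat u-\phi$ and $K-W-K_\phi$ are $O(\delta)$.
\end{proof}

For $\beta>0$ we introduce
\begin{align*}
B_x^\xi&=\big(\nabla_xc_x+c^*(j_x^\xi)a_0^2,\ V_{\rm ext}^{1/2}(x)c_x\big),\\
A^\xi_{xy}&=c_xc_y+k^\xi(x,y)a_0^2+\big(\phi(x)c_y+\phi(y)c_x\big)a_0 .
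\end{align*}
For $\beta=0$ we use the same notation with $\omega=0$ and $w_N=V$.

An \emph{$A$-remainder} is a finite sum of terms
\[
\sqrt N\varsigma(x)\varsigma(y)P_1,\qquad\sqrt N\varsigma(x)P_0c_y,\qquad\sqrt N\varsigma(y)P_0c_x .
\]
Here $\varsigma$ is bounded in $L^2\cap L^\infty$, and the polynomials may depend on $x,y$ with uniform bounds. A \emph{$B$-remainder} is a finite sum of terms
\[
P_0c^\sharp(F(x,\cdot))P_0\quad(\|F\|_2\le C),\qquad\sqrt Nc^*(j^f_x)P_1\quad(\|f\|_{X^2}\le C).
\]
For $\beta>0$, remainders $R^A$ and $R^B$ of the two kinds satisfy
\begin{equation}\label{eq:rem}
\frac1N\int V_N(x-y)\|R^A_{xy}\eta\|^2dxdy+\int\|R^B_x\eta\|^2dx\le C\|\eta\|_\cM^2 .
\end{equation}
This follows from $\|V_N\|_1\le C$ and from
\[
\int\|c^*(j^f_x)\eta\|^2dx\le\big(\|j^f\|_{\rm HS}^2+CN\|j^f\|^2\big)\|\eta\|^2\le\frac CN\|\eta\|^2 .
\]

\begin{lemma}[Sum of squares]\label{lem:squares}
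For $\beta>0$,
\begin{equation}\label{eq:squares}
\cL=\int(B_x^\chi)^*B_x^\xi\,dx+\frac1{2N}\int V_N(x-y)\tilde A_{xy}^*A_{xy}\,dxdy+\mathcal R(\xi,\chi).
\end{equation}
Here $A-A^\xi$ and $\tilde A-A^\chi$ are $\delta$ times $A$-remainders, $\mathcal R(\phi,\phi)=P_2$, and $\mathcal R(\xi,\chi)-\mathcal R(\phi,\phi)=\delta P_2$.

For $\beta=0$, we have $|\la\eta',(\cL-\cH_\phi)\eta\ra|\le C\delta\|\eta'\|_\cM\|\eta\|_\cM$.
\end{lemma}

\begin{proof}
The scalar $\vartheta$ drops out of $\cL$. Conjugation by $\Gamma(G/\vartheta)$ replaces $a_x$ by $\alpha_x=\xi(x)a_0+d_x$ and $a_x^*$ by $\tilde\alpha_x^*$, where $\tilde\alpha_x=\chi(x)a_0+\tilde d_x$ and
\[
d_x=c_x-\xi(x)c(\chi),\qquad\tilde d_x=c_x-e^{-\kappa}\phi(x)c(\xi).
\]
Both $c(\chi)$ and $c(\xi)$ are $\delta P_1$. Hence
\[
A_{xy}=\alpha_x\alpha_y-(1-\omega(x-y))\xi(x)\xi(y)a_0^2
\]
has the stated form, and so does its analogue $\tilde A$ built from $\tilde\alpha$ and $\chi$. Put $\Phi=w_N*\varrho$ and $\nu_1=\int(w_N\omega)(x-y)\varrho(x)\varrho(y)$. Since $V_N(1-\omega)=w_N$,
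\begin{align*}
\Gamma(G)\mathcal V_N\Gamma(G)^{-1}={}&\frac1{2N}\int V_N\tilde A^*A+\frac1{2N}\Big(\nu_1+\int\varrho\Phi\Big)a_0^{*2}a_0^2\\
&+\frac1N\int\Phi(x)\big(\bar\chi(x)a_0^{*2}a_0d_x+\xi(x)\tilde d_x^*a_0^*a_0^2\big)\\
&+\frac1{2N}\int w_N(x-y)\big(\bar\chi(x)\bar\chi(y)a_0^{*2}d_xd_y+\xi(x)\xi(y)\tilde d_x^*\tilde d_y^*a_0^2\big).
\end{align*}
For $\beta<1$ we have $\Phi=w*\varrho$. For $\beta=1$, \eqref{eq:wN} lets us make this replacement at the cost of a polynomial $P_2$.

We add $-\int(w*\varrho)\tilde\alpha^*\alpha+N\nu/2$ and use $a_0^*a_0=N-\cN$ on the $N$-particle sector. The terms proportional to $\nu$ sum to $\nu(\cN^2+\cN-N)/2N$. The terms linear in $d$ sum to
\[
-\frac1Na_0^*(\cN+1)\int(w*\varrho)\bar\chi\,d_x ,
\]
and similarly for $\tilde d^*$. These terms and $\int(w*\varrho)\tilde d^*d$ have order two. In the last line of the expansion, replacing $d,\tilde d$ by $c$ costs another $P_2$. Thus
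\begin{equation}\label{eq:Lexp}
\cL=\dG(q(-\Delta+V_{\rm ext})q)+\mathcal P(w_N)+\frac{\nu_1}{2N}a_0^{*2}a_0^2+\frac1{2N}\int V_N\tilde A^*A+P_2,
\end{equation}
where, with $w_N$ evaluated at $x-y$,
\[
\mathcal P(w_N)=\frac1{2N}\big(a_0^{*2}c(w_N\,\chi\otimes\chi)+c^*(w_N\,\xi\otimes\xi)a_0^2\big).
\]

Let $\beta>0$. We claim that the first three terms in \eqref{eq:Lexp} equal $\int(B^\chi)^*B^\xi+P_2$. After an integration by parts, \eqref{eq:omega} shows that the cross terms of this product give $\mathcal P(w_N)-\mathcal P(U)$, and $\mathcal P(U)=P_2$. There are also terms in which the derivative falls on $\chi$ or $\xi$. After symmetrization their kernels have the form
\[
\tfrac12\nabla\omega(x-y)\cdot\big(\nabla\chi(x)\chi(y)-\chi(x)\nabla\chi(y)\big),
\]
with $L^2$-norm at most $C\||x|\nabla\omega\|_2\|\chi\|_{H^2}^2\le C/N$. So they have order two.

The last term of the product is
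\[
a_0^{*2}a_0^2\int\big(c^*(j_x^\xi)c(j_x^\chi)+\la j_x^\chi,qj_x^\xi\ra\big)dx .
\]
Since $\|j^\xi\|\|j^\chi\|\le CN^{-2}$, its first part has order two, and $q$ may be dropped in the second. The function $\mathsf m(z)=\int\varrho(x)\varrho(x-z)dx$ lies in $W^{2,\infty}$, and
\[
\int\la j_x^\chi,j_x^\xi\ra dx=\int|\nabla\omega|^2\mathsf m=-\int\mathsf m\,\omega\Delta\omega+\frac12\int\omega^2\Delta\mathsf m=\frac{\nu_1}{2N}+O(N^{-2}).
\]
This proves \eqref{eq:squares}. Every coefficient and kernel in $\mathcal R$ is multilinear in $\xi$, $\chi$, their conjugates and $e^{-\kappa}$. The same estimates applied to differences therefore give $\mathcal R(\xi,\chi)-\mathcal R(\phi,\phi)=\delta P_2$.

Let $\beta=0$. By \eqref{eq:hardy}, $\mathcal P(V)$ has order two and is Lipschitz in the same sense. Both $A$ and $\tilde A$ equal $A^\phi$ plus $\delta$ times a remainder $R^A$ whose functions $\varsigma$ are bounded in $H^1$. Moreover,
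\[
\int\Big(\big(1+V^2(x-y)\big)\|R_{xy}^A\eta\|^2+\|A_{xy}^\phi\eta\|^2\Big)dxdy\le CN\|\eta\|_\cM^2 .
\]
The last claim follows from \eqref{eq:Lexp} by the Cauchy--Schwarz inequality.
\end{proof}

For $\beta>0$ we conclude that
\begin{equation}\label{eq:HE}
\cH_\phi=\cE+P_2,\qquad \cE=\int(B^\phi)^*B^\phi+\frac1{2N}\int V_N(A^\phi)^*A^\phi\ge0 .
\end{equation}
We write $\|\eta\|_\cE^2=\la\eta,(\cE+\cM)\eta\ra$.

The factors in \eqref{eq:squares} carry the kernels $k^\xi$ and $k^\chi$ instead of $k^\phi$. For $\beta=1$ this mismatch can cost an energy of order $N\delta^2$. To remove it, put
\[
T=e^{-\cC_\chi^*}e^{\cC_\xi},\qquad\cC_f=\tfrac12c^*(k^f-k^\phi)a_0^2 .
\]

\begin{lemma}[Restoring the correlations]\label{lem:T}
For $\beta>0$,
\[
|\la\eta',(T\cL T^{-1}-\cH_\phi)\eta\ra|\le C\delta\|\eta'\|_\cE\|\eta\|_\cE .
\]
If $\ell^{1/2}\|\phi\|_4^2$ is small enough, the vector $\Theta=\exp(-\frac12c^*(k^\phi)a_0^2)\phi^{\otimes N}$ satisfies $\|\Theta-\phi^{\otimes N}\|\le1/10$ and $\|\Theta\|_\cE\le C$.
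\end{lemma}

\begin{proof}
Let $k=k^\xi-k^\phi$; the kernel $k^\chi-k^\phi$ behaves in the same way. We have $|k(x,y)|\le\delta\omega(x-y)\varsigma(x)\varsigma(y)$. In the notation of \eqref{eq:conj}, it follows that
\[
N\|k\|_2\le C\delta,\qquad b_x=\delta\varsigma(x)P_1,\qquad N|k-\tilde k|(x,y)\le C\delta\varsigma(x)\varsigma(y).
\]
We make three observations.

First, conjugation by $e^{\cC_\xi}$ turns $A^\xi,B^\xi$ into $A^\phi,B^\phi$ plus $\delta$ times remainders. For $A$ this is read off from \eqref{eq:conj} and the last display. For $B$, the kernels
\[
j^\xi-j^\phi-\nabla_x(q\otimes1)k\qquad\text{and}\qquad V_{\rm ext}^{1/2}(x)(q\otimes1)k
\]
have $L^2$-norm $O(\delta/N)$, because the terms containing $\nabla\omega$ cancel.

Second, conjugation by $e^{-\cC_\xi^*}$ changes $A^f,B^f$ by $\delta$ times remainders, for any $f$ bounded in $X^2$. Indeed it fixes $c_x$, and it changes $a_0$ by $\delta P_1$ and $a_0^2$ by $\delta\sqrt NP_1$. It changes $c^*(j_x^f)$ by $\delta N^{-1}P_0c(F(x,\cdot))$, where $\delta\|F\|_2\le CN^2\|k\|_2\|j^f\|\le C\delta$.

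Third, both conjugations map remainders to remainders. This follows from Lemma~\ref{lem:C}(a) together with the formulas just used for $c_y$ and $c^*(j^f_x)$. A factor $c^\sharp(F(x,\cdot))$ produces only terms of its own type.

Since $(T^*)^{-1}=e^{\cC_\chi}e^{-\cC_\xi^*}$, both $TB^\xi T^{-1}$ and $(T(B^\chi)^*T^{-1})^*$ equal $B^\phi$ plus $\delta$ times a remainder. The same holds for $A$ and $\tilde A$. Also $T\mathcal R(\xi,\chi)T^{-1}=\mathcal R(\phi,\phi)+\delta P_2$. The first claim follows from \eqref{eq:squares} and \eqref{eq:rem}.

For $\Theta$, apply Lemma~\ref{lem:C}(b) with $\varkappa=N\|k^\phi\|_2\le C\ell^{1/2}\|\phi\|_4^2$. It bounds $\|\Theta-\phi^{\otimes N}\|$ and $\|\Theta\|_\cM$. By the first observation with $k=k^\phi$, commuting $A^\phi,B^\phi$ through the exponential turns them into $c_xc_y$ and $(\nabla c_x,V_{\rm ext}^{1/2}c_x)$ plus remainders. Only the remainders survive on $\phi^{\otimes N}$, and they create a bounded number of excitations. So \eqref{eq:rem} and Lemma~\ref{lem:C}(b) give $\|\Theta\|_\cE\le C$.
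\end{proof}

In case (II), the trial state $\Theta$ and \eqref{eq:BSS} give $|e_N|\le C$. We combine \eqref{eq:BSS} and \eqref{eq:HE} with $H_N\ge E_N$ and obtain, for $\phi=\varphi$,
\begin{equation}\label{eq:gap}
\cH_\varphi-e_N\ge\theta\big(c(\cE+\cM)-C\big)\qquad\text{for every }\theta\in[0,1].
\end{equation}

\medskip
\textit{The equation for the dressed vector.} Put $\eta=T\tilde\eta$, with $T=1$ in case (I). Let $\beta>0$. In the frame transported by the unitary flow of $-J$, both $a_0$ and $q$ are constant. Therefore $\dot\cC_\xi+[\dG(J),\cC_\xi]=\frac12c^*(k')a_0^2$ for some kernel $k'$, and this operator commutes with $\cC_\xi$. Differentiating $k^\xi-k^\phi=\omega(e^{2\kappa}\hat u\otimes\hat u-\phi\otimes\phi)$ gives
\[
N\|k'\|_2\le C_V\ell^{1/2}\|\xi\|_4^2|\dot\kappa|+C(\delta\|\dot\phi\|_2+\delta_1),\qquad\delta_1=\|\partial_s(\hat u-\phi)\|_2+\|\partial_s(\hat v-\phi)\|_2 ,
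\]
where $C_V$ depends only on $V$. The same holds for $\cC_\chi$.

Let $Q$ be one plus the largest $L^4$-norm of $\varphi$ and of $\varphi_{t'}$ for $t'$ between $t_0$ and $t$. The energy of \eqref{eq:eff} changes by at most $\int\|\partial_tW\|_\infty dt$. So $Q$ is bounded independently of $t_0$ in case (II), and independently of $t$ and $\tau$ in case (III). We now fix $\ell$ so that $\ell^{1/2}Q^2$ is sufficiently small, depending only on $V$.

Lemmas \ref{lem:C}, \ref{lem:frame} and \ref{lem:T} then give, for small $\delta$,
\begin{equation}\label{eq:master}
\begin{gathered}
\dot\eta=-\big[\dG(J)-\dot\kappa\cN+\zeta(\cH_\phi-e_N+\mathcal W)+\mathcal X\big]\eta,\\
|\la\eta',\mathcal X\eta\ra|\le C\delta(|\zeta|+\|\dot\phi\|_2)\|\eta'\|_\cE\|\eta\|_\cE+\big(\tfrac12|\dot\kappa|+C\delta_1\big)\|\eta'\|_\cM\|\eta\|_\cM .
\end{gathered}
\end{equation}
In case (I) the equation holds with $|\la\eta',\mathcal X\eta\ra|\le C\delta\|\eta'\|_\cM\|\eta\|_\cM$, by Lemma~\ref{lem:squares}.

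\begin{lemma}[Upper bound]\label{lem:upper}
There are $\lambda_1,C>0$ such that $|Z_N(\lambda)e^{-NS_N(\lambda)}|\le C$ for all complex $|\lambda|\le\lambda_1$.
\end{lemma}

\begin{proof}
We take $\phi=v/\|v\|_2$ for $|s|<1$, so that $\hat v=\phi$ there, and $\phi=\varphi$ for $|s|>1$. The function $\kappa$ will be odd. We show that $\|\eta_s\|$ stays bounded.

\textit{The part $|s|>1$.} We first choose $\kappa_1>0$ small. Then we take $t_0$ so negative, or $\tau_0$ so small, that $\hat u-\varphi$, $\hat v-\varphi$ and $W$ are $O(\delta_0/\varpi)$ with $\delta_0\ll\kappa_1$. This persists for small $\hat\eps$ and $\lambda$, by Section~\ref{sec:prop}.

In case (II) put $\kappa=\kappa_1/\varpi$ for $s<-1$. Equation \eqref{eq:bvp} and $K_\varphi\varphi=0$ give $\delta_1\le C\delta_0/\varpi$. Hence $\dot\kappa\cN$, $\zeta\mathcal W$ and $\mathcal X$ are bounded as forms by $C\kappa_1\varpi^{-1}(\cE+\cM)$. Since $\Re\zeta=1$, \eqref{eq:gap} with $\theta=C'\kappa_1/\varpi\le1$ yields
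\[
\partial_s\|\eta\|^2\le C\varpi^{-1}\|\eta\|^2 .
\]
The coefficient is integrable.

In case (III) we have $\tau/2\le\zeta\le\tau$ and $\delta_1\le C\tau$. Put $\kappa(-1-)=\kappa_1$ and $\dot\kappa=-M_0\tau$, with $M_0$ large and $M_0\tau_0\le\kappa_1$. Then \eqref{eq:HE} and \eqref{eq:master} give
\begin{equation}\label{eq:cap}
\partial_s\|\eta\|^2\le-\tfrac\tau2\|\eta\|_\cE^2+C\tau\|\eta\|^2 .
\end{equation}
In case (III), none of these choices depends on $t$.

\textit{The part $|s|<1$.} Let $\beta>0$. For $s<0$ put $\kappa=Mr/L$, so that $\dot\kappa=-Mr$ on both sides of $0$. If $|\lambda|\le\eps/L$, then \eqref{eq:y} gives
\[
\delta\le C(M+1)r/L,\qquad\delta_1\le Cr .
\]
By \eqref{eq:slope}, the real part of $\zeta\mathcal W$ is bounded by $Cr\cN$. Thus \eqref{eq:HE} and \eqref{eq:master} imply
\[
\tfrac12\partial_s\|\eta\|^2\le-r\Big(1-\frac{C(M+1)}L\Big)\|\eta\|_\cE^2-r\Big(\frac M2-C\Big)\|\eta\|_\cM^2+Mr\|\eta\|^2,
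\]
with $C$ independent of $M,L,\eps$. We choose $M$ large, then $L$ large, then $\eps>0$ small. The first two terms are then nonpositive.

In case (I) put $\kappa=\kappa_1e^{M|s|}$ for $s<0$. For $|\lambda|\le\kappa_1$ we have $\delta\le C|\kappa|$. Since $\zeta$ is imaginary,
\[
\tfrac12\partial_s\|\eta\|^2\le|\kappa|\la\eta,(-M\cN+C\cM)\eta\ra .
\]
We choose $M\ge C$ and then $\kappa_1$ small.

\textit{The jumps.} At $s=0$, and at $s=\pm1$ if $\beta>0$, the function $\kappa$ drops by an amount $4\theta>0$, with $|\kappa_\pm|\le8\theta$. Subscripts $\pm$ denote one-sided limits. The number
\[
d_*=|\lambda|+\sum_\pm\big(\|\hat u_\pm-\phi_\pm\|_{X^2}+\|\hat v_\pm-\phi_\pm\|_{X^2}\big)
\]
is $O(|\lambda|)$ at $s=0$ and $O(\delta_0)$ at $s=\pm1$. So $d_*\ll\theta$ once $\lambda_1$ is small.

Let $\mathsf B=G_+e^{\lambda O}G_-^{-1}$ at $s=0$, and $\mathsf B=G_+G_-^{-1}$ at $s=\pm1$. Then $\eta_+=T_+\Gamma(\mathsf B)T_-^{-1}\eta_-$. By \eqref{eq:jump}, $\mathsf B\phi_-=\phi_+$ and $\mathsf B^*\phi_+=\phi_-$. So $\mathsf B$ maps $\phi_-^\perp$ to $\phi_+^\perp$. By the formulas for $G$ and $G^{-1}$, its norm there is at most $e^{-4\theta}(1+Cd_*)\le e^{-2\theta}$. Consequently
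\[
\|e^{\theta\cN_+}\Gamma(\mathsf B)e^{\theta\cN_-}\|\le1 .
\]
The kernels in $T_\pm$ satisfy $N\|k\|_2\le C_V\ell^{1/2}Q^2\theta+Cd_*\ll\theta$. Lemma~\ref{lem:C}(b), applied to each exponential with $\theta/2$, bounds $\|T_+e^{-\theta\cN_+}\|$ and $\|e^{-\theta\cN_-}T_-^{-1}\|$ by $4$. Hence $\|\eta_+\|\le16\|\eta_-\|$.

\textit{The ends.} In cases (I) and (III), $Gu=\phi$ shows that the initial value of $\eta$ is $T\phi^{\otimes N}$. At the right end, $G^*\phi=\varphi/\bar m$ shows that
\begin{equation}\label{eq:end}
Z_N(\lambda)e^{-NS_N(\lambda)}=\la(T^*)^{-1}\phi^{\otimes N},\eta\ra .
\end{equation}
Both $T\phi^{\otimes N}$ and $(T^*)^{-1}\phi^{\otimes N}$ equal $\phi^{\otimes N}+O(\delta)$, by Lemma~\ref{lem:C}(b).

In case (II), for fixed $N$, we have $T\to1$ at both ends, $G\to1$ at $-\infty$ and $G\to1/m$ at $+\infty$. Thus $\|\eta_s\|\to1$ at $-\infty$, and \eqref{eq:Zinf} gives $|Z_Ne^{-NS}|\le\liminf_{s\to\infty}\|\eta_s\|$.

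By Lemma~\ref{lem:def}, the action on the deformed path equals the undeformed one.
\end{proof}

\begin{lemma}[Normalization]\label{lem:lower}
We have $|Z_N(0)e^{-NS_N(0)}|\ge1/2$.
\end{lemma}

\begin{proof}
In cases (I) and (II), $Z_N(0)=1$ and $S(0)=0$. In case (III) neither $Z_N(0)$ nor $S_N(0)$ depends on $t$. So we take $t=\eps=0$, remove the interval $[-1,1]$, and use $\phi=\varphi$ throughout. Let $\kappa(\pm1)=0$ and $\dot\kappa=-M_0\tau$. There are no jumps, and $\delta\le C\tau$.

By \eqref{eq:cap}, $\|\eta_s\|\le1+C\tau$ and $\tau\int\|\eta\|_\cE^2ds\le C$. By \eqref{eq:master} and Lemma~\ref{lem:T},
\[
|\la\Theta,\eta_2-\eta_{-2}\ra|\le C\tau\|\Theta\|_\cE\int\|\eta\|_\cE\,ds\le C\sqrt\tau .
\]
Since $\|\Theta-\varphi^{\otimes N}\|\le1/10$, \eqref{eq:end} gives $|Z_N(0)e^{-NS_N(0)}-1|\le1/5+C\sqrt\tau$. It remains to decrease $\tau_0$.
\end{proof}

By Lemmas \ref{lem:upper} and \ref{lem:lower}, the holomorphic function
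\[
F_N(\lambda)=e^{-N\Lambda_N(\lambda)}Z_N(\lambda)/Z_N(0)
\]
is bounded on $|\lambda|\le\lambda_1$, uniformly in $N$, and $F_N(0)=1$. The Schwarz lemma gives $|F_N(\lambda)-1|\le C|\lambda|$. On a smaller disc, $R_N=\log F_N$ is therefore holomorphic and $O(|\lambda|)$. All estimates involved $O$ only through its two norms. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary \ref{cor:ldp}}

(a) Take $O=1-|\varphi_{N,t}\ra\la\varphi_{N,t}|$. The solution for $\lambda=0$ satisfies \eqref{eq:jump} for every $\lambda$. Hence $\Lambda_N=0$, and Theorem~\ref{thm:main} gives the claim.

(b) By Cauchy's estimates, Theorem~\ref{thm:main} shows for every observable that the mean and variance of $\cO_N$, divided by $N$, tend to $\Lambda'(0)=\la\varphi_t,O\varphi_t\ra$ and $\Lambda''(0)$.

Let $f\ne0$ be the component of $O\varphi_t$ orthogonal to $\varphi_t$, and put $O'=i|f\ra\la\varphi_t|-i|\varphi_t\ra\la f|$. Then $|\la\varphi_t,[O,O']\varphi_t\ra|=2\|f\|_2^2$. The uncertainty relation gives $\operatorname{Var}(\cO_N)\operatorname{Var}(\cO_N')\ge cN^2$. Since $\operatorname{Var}(\cO'_N)\le CN$, we get $\Lambda''(0)>0$. Thus $I$ is analytic near $0$, and $I_N\to I$ uniformly there.

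For small $x\ge0$, let $\lambda\ge0$ solve $\Lambda_N'(\lambda)=\Lambda_N'(0)+x$, and put $\sigma^2=\Lambda_N''(\lambda)$. Tilt the law of $\cO_N$ by $e^{\lambda\cO_N}$. Under the tilted law, $\mathsf Y=(\cO_N-N\Lambda_N'(\lambda))/(\sigma\sqrt N)$ has characteristic function
\[
\exp\Big(-\frac{p^2}2+O\Big(\frac{|p|+|p|^3}{\sqrt N}\Big)\Big),\qquad|p|\le c\sqrt N .
\]
By Esseen's smoothing inequality, its distribution function is within $CN^{-1/2}$ of the standard Gaussian one. The probability in \eqref{eq:cramer} therefore equals
\[
e^{-NI_N(x)+R_N(\lambda)}\,\mathbb E_\lambda\big[e^{-\lambda\sigma\sqrt N\mathsf Y}\mathbf 1_{\mathsf Y\ge0}\big]
=e^{-NI_N(x)+O(x)}\big(\mathsf M(\lambda\sigma\sqrt N)+O(N^{-1/2})\big).
\]
Now $\lambda\sigma=(x/\sigma_N)(1+O(x))$. Moreover, $\mathsf M(y)$ is comparable to $(1+y)^{-1}$ and $|\mathsf M'(y)|\le C(1+y)^{-2}$. This proves \eqref{eq:cramer}. After decreasing $x_0$, \eqref{eq:ldp} follows from \eqref{eq:cramer} and $\Lambda_N\to\Lambda$.\qed

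\end{document}
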